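\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cy}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[tm]{Remark}
\newtheorem{qn}[tm]{Question}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Sy}{{\mathcal S}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\area}{area}
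\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\SO}{SO}

\begin{document}
\title{The spectral norm of a hyperk\"ahler manifold is unbounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact irreducible hyperk\"ahler manifold with $b_2(M)\geq 6$, and let $\omega$ be a K\"ahler form on $M$. We prove that the spectral norm on $\Ham(M,\omega)$ is unbounded, with coefficients in any field. In fact, every finite metric space embeds isometrically in $\Ham(M,\omega)$. No rationality assumption is made on $\omega$. The proof constructs, for each $E$, a family of Lagrangian tori bounding no holomorphic disk of area at most $E$. For a very general $\omega$, these tori are built from magnetic orbits near a fiber of a Lagrangian fibration that belongs to a nearby symplectic form.
\end{abstract}

\maketitle
\pagestyle{plain}
\tableofcontents

\section{Introduction}\label{sec:intro}
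\subsection{Background}

We begin with the notions from hyperk\"ahler geometry and Floer theory that enter the statements. General references are \cite{GHJ} and \cite[Chapter 12]{MS}.

\begin{df}
A {\bf hyperk\"ahler structure} on a manifold $M$ consists of a metric $g$ and parallel orthogonal complex structures $I,J,K$ with $IJ=K=-JI$. If $M$ is compact of dimension $4n$, the structure is {\bf irreducible} when the holonomy group of $g$ is $\mathrm{Sp}(n)$. We write $\omega_I,\omega_J,\omega_K$ for the K\"ahler forms, and $\Omega=\omega_J+\sqrt{-1}\omega_K$. A symplectic form is of {\bf hyperk\"ahler type} if it equals $\omega_J$ for some irreducible hyperk\"ahler structure.
\end{df}

\begin{rem}
By the theorems of Yau and Moser, any K\"ahler form on an irreducible holomorphic symplectic manifold is isotopic to a form of hyperk\"ahler type. The known deformation types have $b_2\in\{7,8,22,23,24\}$.
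\end{rem}

Let $(M,\omega)$ be a closed connected symplectic manifold with $c_1=0$, and fix a field of coefficients. Floer theory assigns to each Hamiltonian $H:S^1\times M\to\R$ a real number $c(H)$, the spectral invariant of the fundamental class \cite{Sc,Oh}. Let $\phi_H$ denote the time-one map of $H$, and let $\overline H$ be the Hamiltonian of the inverse isotopy.

\begin{df}
The {\bf spectral norm} of $\phi_H\in\Ham(M,\omega)$ is
\[
\gamma(\phi_H)=c(H)+c(\overline H).
\]
\end{df}

We recall in Section~\ref{sec:floer} why this number depends only on $\phi_H$. The formula $\gamma(\phi\psi^{-1})$ defines a bi-invariant metric on $\Ham(M,\omega)$, and $\gamma(\phi)$ is at most the Hofer norm $\|\phi\|$.

On $\C P^n$ the spectral norm is bounded, as a consequence of the relations in quantum homology \cite{EP03}. When $c_1=0$, every quantum homology class of less than top degree is nilpotent, and that argument is unavailable. This leaves the following open problem, whose analog for symplectically aspherical manifolds is studied in \cite{Mai}.

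\begin{qn}\label{qn:main}
Is $\gamma$ unbounded on every closed symplectic manifold of positive dimension with $c_1=0$?
\end{qn}

\subsection{Main Results}

We answer Question~\ref{qn:main} for hyperk\"ahler manifolds with $b_2\geq6$. For a function $f$, write $\osc f=\max f-\min f$.

\begin{tm}\label{tm:main}
Let $\omega$ be a symplectic form of hyperk\"ahler type on a compact manifold $M$ with $b_2(M)\geq 6$. For each $C>0$ there is a smooth function $\tau:M\to[0,1]$ such that
\[
\gamma(\phi_{f\circ\tau})=\|\phi_{f\circ\tau}\|=\osc f
\]
for all $f\in C^\infty([0,1])$ with $\osc f\leq C$, and for all coefficient fields. In particular, $\gamma$ is unbounded.
\end{tm}

\begin{cy}\label{cy:metric}
For $(M,\omega)$ as in Theorem~\ref{tm:main}, every finite metric space admits an embedding in $\Ham(M,\omega)$ that is isometric for both the spectral metric and Hofer's metric.
\end{cy}

A standard way to bound $\gamma$ from below is to find two disjoint Lagrangian submanifolds with non-vanishing Floer homology. The fibers of a holomorphic Lagrangian fibration serve this purpose for $\omega_J$. However, they are Lagrangian only for forms whose classes lie in a countable union of hyperplanes of $H^2(M,\R)$. For all other forms, the following theorem provides a substitute.

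\begin{tm}\label{tm:tori}
Let $(M,\omega)$ be as in Theorem~\ref{tm:main}, and let $E>0$. There exist an $\omega$-tame almost complex structure $\Theta$, a smooth function $\tau:M\to[0,1]$, and Lagrangian tori $L_t\subset\tau^{-1}(t)$ for $t\in[0,1]$, such that the following hold.
\begin{enumerate}
\item\label{it:sph} Every $\Theta$-holomorphic sphere is constant.
\item\label{it:disk} Every $\Theta$-holomorphic disk with boundary on one of the tori $L_t$ and with symplectic area at most $E$ is constant.
\end{enumerate}
\end{tm}

\begin{rem}
The proof uses the hyperk\"ahler SYZ theorem, stated below as Theorem~\ref{tm:syz}. For the known deformation types, that result is in the published literature. For other deformation types, should any exist, we rely on the recent preprint \cite{OAI}.
\end{rem}

\begin{rem}
Question~\ref{qn:main} is not settled here beyond the hyperk\"ahler case. Also, the function $\tau$ depends on $C$. Thus, we do not claim that for every $\omega$ there is a single flow along which $\gamma$ grows linearly.
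\end{rem}

The tori of Theorem~\ref{tm:tori} lie close to a holomorphic Lagrangian $F$, but they are far from being graphs over it. They wind around $F$ many times, and their sheets accumulate as $E$ grows. So, we need to control holomorphic curves knowing only that their boundaries are near $F$. The next result does this. For $\theta\in\R$, put
\[
\Theta_\theta=\cos\theta\, J+\sin\theta\, K.
\]

\begin{tm}\label{tm:conf}
Let $(M,g,I,J,K)$ be a compact hyperk\"ahler manifold, and let $F\subset M$ be a non-empty closed submanifold with $\Omega|_F=0$. For all but countably many $\theta$, the following hold.
\begin{enumerate}
\item\label{it:closed} Every closed connected $\Theta_\theta$-holomorphic curve is constant.
\item\label{it:conf} For each neighborhood $V$ of $F$ and each $A>0$, there is a neighborhood $W$ of $F$ with this property. If $\Sigma$ is a compact connected Riemann surface with non-empty boundary, and $u:\Sigma\to M$ is $\Theta_\theta$-holomorphic with $u(\partial\Sigma)\subset W$ and $\area_g(u)\leq A$, then $u(\Sigma)\subset V$.
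\end{enumerate}
\end{tm}

\subsection{Outline of paper}

Section~\ref{sec:floer} shows that a Lagrangian torus with no holomorphic disks of small area bounds $c(H)$ from below, provided the oscillation of $H$ is small in comparison. Section~\ref{sec:conf} contains the proof of Theorem~\ref{tm:conf}. Section~\ref{sec:mag} treats the forms close to $\omega_J$ when $(M,I)$ has a Lagrangian fibration. Near a fiber, such a form looks like the phase space of a charged particle on a torus in a weak magnetic field. The cyclotron orbits bound disks of very large area, and we assemble them into Lagrangian tori. Section~\ref{sec:per} shows that every form of hyperk\"ahler type can be moved by diffeomorphisms into the range of Section~\ref{sec:mag}. The main theorems are deduced in Section~\ref{sec:proofs}.

Unboundedness of $\gamma$ is known for symplectically aspherical manifolds that contain an incompressible Liouville domain with non-zero symplectic cohomology \cite{Mai}. It also holds in the presence of a non-constant autonomous Hamiltonian with no non-constant contractible periodic orbits; see \cite{U13}. Usher \cite{U12} found such Hamiltonians for many irrational forms, including forms on K3 surfaces. When $\omega=\omega_J$ and $(M,I)$ has a Lagrangian fibration, unboundedness follows from the absence of holomorphic disks proved by Solomon and Verbitsky \cite{SV} and the heaviness theorem of \cite{FOOO}. The contribution of the present paper is to treat all forms of hyperk\"ahler type, in all dimensions.

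Several of our tools come from earlier work. The selection of a generic $\theta$ by counting homology classes is due to Verbitsky \cite{V04} for closed curves, which gives Theorem~\ref{tm:conf}\ref{it:closed}, and to Solomon and Verbitsky \cite{SV} for curves with boundary. The latter paper also proves a version of Theorem~\ref{tm:conf}\ref{it:conf}, by Gromov compactness, for boundaries on small Hamiltonian deformations of holomorphic Lagrangians. The argument of Section~\ref{sec:floer} combines the half-cylinder count of Albers \cite{Al} and Entov and Polterovich \cite{EP09} with Chekanov's energy truncation \cite{Ch}; see also \cite{KS}. The idea of spreading an open condition over all irrational forms by means of dense orbits is taken from Entov and Verbitsky \cite{EV}.

\section{Spectral invariants below the disk threshold}\label{sec:floer}

In this section, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2m$ with $c_1=0$. Maxima, minima and oscillations of Hamiltonians are taken over $S^1\times M$ unless another set is indicated. Our goal is the following estimate.

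\begin{tm}\label{tm:control}
Let $L\subset M$ be a Lagrangian torus, let $\Theta$ be an $\omega$-tame almost complex structure, and let $E>0$. Suppose that $\Theta$-holomorphic spheres, and $\Theta$-holomorphic disks with boundary on $L$, are constant whenever their symplectic area is at most $E$. Then every Hamiltonian $H$ with $\osc H<E/2$ satisfies
\[
c(H)\geq\min_{S^1\times L}H.
\]
\end{tm}

We first fix conventions. Since $c_1=0$, the classical construction of Floer homology applies \cite{HS,PSS,MS}. We allow tame almost complex structures, and measure energy by $\int\omega(\partial_su,\Theta\partial_su)\,ds\,dt$. Define $X_H$ by $\iota_{X_H}\omega=-dH$. The action of a loop $x$ with capping disk $w$ is
\[
\A_H(x,w)=\int_0^1H(t,x(t))\,dt-\int w^*\omega.
\]
It decreases along solutions of Floer's equation
\begin{equation}\label{eq:floer}
\partial_su+\Theta_{s,t}\big(\partial_tu-X_H(u)\big)=0.
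\end{equation}

Suppose $H$ is non-degenerate. A Floer chain is a formal linear combination of capped one-periodic orbits having finitely many terms above any given action. Its level, denoted by $\lev$, is the largest action that occurs. The grading is normalized so that the maximum of a small Morse function has degree $2m$.

Choose a non-decreasing function $\beta:\R\to[0,1]$ that vanishes for $s\leq0$ and equals $1$ for $s\geq1$. Counting rigid finite energy solutions of \eqref{eq:floer} on $\R\times S^1$, with $H$ replaced by $\beta(s)H$, gives the PSS cycle $\alpha$. It has degree $2m$ and $\lev\alpha\leq\max H$. The number $c(H)$ is the infimum of the levels of the cycles homologous to $\alpha$. We use two standard properties.
\begin{enumerate}
\item\label{it:cont} $|c(H)-c(H')|\leq\max|H-H'|$, so $c$ extends to all Hamiltonians. Moreover, $c(H)\leq\max H$. See \cite{Oh}.
\item\label{it:depth} For $\delta>0$, each Floer boundary $b$ can be written as $\partial\sigma$ with $\lev\sigma\leq\lev b+\osc H+\delta$. This is the boundary depth estimate of \cite{U11}.
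\end{enumerate}

\begin{rem}
Composing the isotopy of $H$ with a Hamiltonian loop replaces $[M]$, in the definition of $c(H)$, by an invertible homogeneous quantum homology class \cite{Se}, up to a shift of the action. As $c_1=0$, that class is a Novikov scalar times $[M]$. So, $c(H)$ and $c(\overline H)$ change by opposite constants, and $\gamma$ is well defined on $\Ham(M,\omega)$.
\end{rem}

Now let $L,\Theta,E,H$ be as in Theorem~\ref{tm:control}, with $H$ non-degenerate, and put $a=\min_{S^1\times L}H$. By Gromov compactness, there is a $C^\infty$ neighborhood $\J$ of $\Theta$ all of whose members are tame and satisfy the same hypothesis on spheres and disks. Every family of almost complex structures below is chosen generically with values in $\J$, including the families that define $\partial$ and $\alpha$. Therefore, \emph{no bubbling occurs in a sequence of solutions of energy at most $E$.}

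Choose $z\in L$ that is not the initial point of a one-periodic orbit. For a capped orbit $\bar x=(x,w)$, let $\M(\bar x)$ be the space of solutions
\[
u:(-\infty,0]\times S^1\to M
\]
of \eqref{eq:floer} with
\[
\lim_{s\to-\infty}u(s,\cdot)=x,\qquad u(0,\cdot)\subset L,\qquad u(0,0)=z,
\]
such that the disk $w\#u$ has symplectic area zero and Maslov index zero. Here $\Theta_{s,t}$ agrees for $s\ll0$ with the family defining $\partial$. By the choice of $z$, no solution is independent of $s$. Thus, for generic $\Theta_{s,t}$, the space $\M(\bar x)$ is a manifold of dimension $\deg\bar x-2m$. We orient it using a spin structure on $L$.

Since $w\#u$ has area zero, the energy of $u\in\M(\bar x)$ is
\begin{equation}\label{eq:energy}
\A_H(\bar x)-\int_0^1H(t,u(0,t))\,dt\leq\A_H(\bar x)-a.
\end{equation}
So, if $\deg\bar x=2m$ and $\A_H(\bar x)\leq a+E$, then $\M(\bar x)$ is finite. Let $e(\bar x)$ be the signed count of its points.

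\begin{lm}\label{lm:e}
The function $e$ extends linearly to chains of degree $2m$ and level at most $a+E$. It has the following properties.
\begin{enumerate}
\item\label{it:e1} If $\lev b<a$, then $e(b)=0$.
\item\label{it:e2} If $\deg\sigma=2m+1$ and $\lev\sigma\leq a+E$, then $e(\partial\sigma)=0$.
\item\label{it:e3} $e(\alpha)=\pm1$.
\end{enumerate}
\end{lm}

\begin{proof}
By \eqref{eq:energy}, the space $\M(\bar x)$ is empty when $\A_H(\bar x)<a$. Hence only finitely many terms of a chain contribute to $e$, and \ref{it:e1} holds.

For \ref{it:e2}, it suffices to consider one capped orbit $\bar y$ of degree $2m+1$ and action at most $a+E$. The space $\M(\bar y)$ is a one-dimensional manifold. Its elements have energy at most $E$ by \eqref{eq:energy}, so there is no bubbling. Its ends therefore correspond to pairs consisting of a rigid Floer trajectory from $\bar y$ to some $\bar x$ and an element of $\M(\bar x)$. The signed count of the ends is $e(\partial\bar y)$, and it vanishes.

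For \ref{it:e3}, note first that $\lev\alpha\leq\max H<a+E$. Consider pairs $(R,u)$, where $R\geq0$ and $u:(-\infty,0]\times S^1\to M$ is a finite energy solution of \eqref{eq:floer} with $H$ replaced by $\beta(s+R)H$. The Hamiltonian term vanishes for $s\leq-R$, so $u$ extends over $s=-\infty$ to a disk. We require that this disk have boundary on $L$, area zero and Maslov index zero, and that $u(0,0)=z$. For large $R$, we use the almost complex structures obtained by gluing those that define $\alpha$ and $e$. The energy of $u$ equals
\[
\iint\beta'(s+R)H(t,u)\,ds\,dt-\beta(R)\int_0^1H(t,u(0,t))\,dt\leq\osc H<E.
\]
Thus, the pairs $(R,u)$ form a one-dimensional manifold in which no bubbling occurs. Its ends as $R\to\infty$ are counted by $e(\alpha)$.

At $R=0$ there is no Hamiltonian term and the energy is zero. So, the only solution is the constant disk at $z$. Its linearized operator has index $m$. By the energy identity, the kernel consists of the constant maps to $T_zL$. Hence the operator is surjective, and the condition $u(0,0)=z$ is cut out transversely. It follows that $e(\alpha)=\pm1$.
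\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:control}]
By continuity of $c$, we may assume that $H$ is non-degenerate. Suppose $c(H)<a$. Then there is a cycle $b$ of degree $2m$, homologous to $\alpha$, with $\lev b<a$. The boundary $\alpha-b$ has level at most $\max H\leq a+\osc H$. By the boundary depth estimate and the inequality $2\osc H<E$, we can write $\alpha-b=\partial\sigma$ with $\deg\sigma=2m+1$ and $\lev\sigma\leq a+E$. Lemma~\ref{lm:e} gives
\[
\pm1=e(\alpha)=e(b)+e(\partial\sigma)=0,
\]
which is impossible.
\end{proof}

\section{Confinement of holomorphic curves}\label{sec:conf}

This section is devoted to the proof of Theorem~\ref{tm:conf}, and we use the notation of that theorem. Since $\Omega$ is closed and $\Omega|_F=0$, it defines a class in $H^2(M,F;\C)$. Let $P$ be the set of $\theta\in\R$ such that
\[
e^{-\sqrt{-1}\theta}\langle\Omega,h\rangle\in\R_{>0}\qquad\text{for some }h\in H_2(M,F;\Z).
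\]
The set $P$ is countable. Fix $\theta\notin P$, and abbreviate $\Theta=\Theta_\theta$ and $\Omega'=e^{-\sqrt{-1}\theta}\Omega$. The real and imaginary parts of $\Omega'$ are the K\"ahler forms of $\Theta$ and $I\Theta$. Therefore,
\begin{equation}\label{eq:phase}
\Omega'(v,\Theta v)=|v|^2_g,\qquad v\in TM.
\end{equation}
In other words, $u^*\Omega'$ is the area form of $u$ whenever $u$ is $\Theta$-holomorphic.

Let $\rho$ be the distance to $F$, and put $U_r=\{\rho<r\}$. Choose $r_0$ such that $U_{2r_0}$ is a tubular neighborhood of $F$. The next lemma removes $\Omega'$ near $F$ while almost preserving \eqref{eq:phase} up to a non-negative factor.

\begin{lm}\label{lm:cut}
For each $\delta>0$ there exist $s\in(0,r_0/2)$, a smooth function $\chi:M\to[0,1]$ vanishing outside $U_{r_0/2}$, and a closed complex two-form $\widetilde\Omega$ with the following properties.
\begin{enumerate}
\item $\widetilde\Omega$ vanishes on $U_s$ and has the same class as $\Omega'$ in $H^2(M,F;\C)$.
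\item The comass of $\widetilde\Omega-(1-\chi)\Omega'$ is at most $\delta$.
\end{enumerate}
\end{lm}

\begin{proof}
Since $\Omega'|_F=0$, the radial homotopy formula gives a primitive $\lambda$ of $\Omega'$ on $U_{r_0}$ with $|\lambda|=O(\rho)$. Choose $C_0$ such that $d\rho\wedge\lambda$ has comass at most $C_0\rho$. The integral of $1/\rho$ diverges at zero. So, for small enough $s$, there is a function $\chi=\chi(\rho)$ with values in $[0,1]$ such that
\[
\chi=1\text{ for }\rho\leq s,\qquad\chi=0\text{ for }\rho\geq r_0/2,\qquad|\chi'(\rho)|\leq\frac{\delta}{C_0\rho}.
\]
Take
\[
\widetilde\Omega=\Omega'-d(\chi\lambda)=(1-\chi)\Omega'-\chi'(\rho)\,d\rho\wedge\lambda.
\]
The relative class is unchanged because $\chi\lambda$ vanishes along $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:conf}]
A non-constant closed $\Theta$-holomorphic curve would have a positive real period of $\Omega'$ by \eqref{eq:phase}. This is excluded by $\theta\notin P$, so \ref{it:closed} holds.

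To prove \ref{it:conf}, shrink $r_0$ so that $U_{r_0}\subset V$. Consider a $\Theta$-holomorphic map $u:\Sigma\to M$ of area at most $A$ with $u(\partial\Sigma)\subset U_{r_0/2}$. It determines a class
\[
h_u\in H_2(M,U_{r_0/2};\Z)\simeq H_2(M,F;\Z).
\]
Fix closed forms vanishing on $U_{r_0/2}$ that represent a basis of $H^2(M,F;\R)$. Their integrals over $u$ are bounded by a constant times $A$. Hence $h_u$ lies in a finite subset of $H_2(M,F;\Z)$ that depends only on $A$ and $r_0$. So, $\langle\Omega',h_u\rangle$ lies in a finite set $Z\subset\C$. By the choice of $\theta$, the set $Z$ contains no positive real number.

Suppose $u(\Sigma)$ contains a point outside $U_{r_0}$. The ball of radius $r_0/2$ around that point is disjoint from $U_{r_0/2}$, and hence from $u(\partial\Sigma)$. Since $u$ is non-constant, the monotonicity inequality shows that its area outside $U_{r_0/2}$ is at least a constant $A_0>0$ depending only on $g$ and $r_0$.

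Choose $\delta>0$ such that every point of $Z$ is at distance greater than $\delta A$ from the ray $[A_0,\infty)$. Apply Lemma~\ref{lm:cut}, and take $W=U_s$. If $u(\partial\Sigma)\subset W$, then by \eqref{eq:phase},
\[
\langle\Omega',h_u\rangle=\int_\Sigma u^*\widetilde\Omega=\int_\Sigma(1-\chi\circ u)\,d\area_g+\zeta,\qquad|\zeta|\leq\delta A.
\]
If $u(\Sigma)\not\subset U_{r_0}$, the last integral is at least $A_0$. This contradicts the choice of $\delta$. Thus, $u(\Sigma)\subset U_{r_0}\subset V$.
\end{proof}

\section{Magnetic Lagrangian tori}\label{sec:mag}

Let $(M,g,I,J,K)$ be a compact irreducible hyperk\"ahler manifold of real dimension $4n$. A {\bf Lagrangian fibration} of $(M,I)$ is a holomorphic surjection $\pi:M\to B$ onto a normal projective variety of dimension $n$, with connected fibers, such that $\Omega$ vanishes on the smooth fibers. A general fiber is a complex torus. We will prove the following.

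\begin{tm}\label{tm:near}
Suppose $(M,I)$ admits a Lagrangian fibration. For each $E>0$, there is a $C^\infty$ neighborhood $\U$ of $\omega_J$ in the space of symplectic forms such that the conclusion of Theorem~\ref{tm:tori}, with this value of $E$, holds for all $\omega\in\U$.
\end{tm}

Fix a general fiber $F$. Let $q$ denote the Beauville--Bogomolov--Fujiki form on $H^2(M,\R)$, as well as the associated bilinear form. It is rational of signature $(3,b_2-3)$, and $\int_M\eta^{2n}$ is a fixed positive multiple of $q(\eta)^n$. The next lemma is known; see for instance \cite{Og}. We include the short proof.

\begin{lm}\label{lm:rank}
The image of $H^2(M,\R)\to H^2(F,\R)$ is one-dimensional. It is spanned by an integral class that is non-degenerate as a skew form on $H_1(F,\R)$.
\end{lm}

\begin{proof}
The case $n=1$ is clear, so let $n\geq2$. Let $\ell$ be the pull-back of an ample class on $B$. Then $q(\ell)=0$, and $\ell^n$ is a positive multiple of the class dual to $F$. Polarizing the formula for $\int_M\eta^{2n}$, we see that
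\[
\int_F\eta_1\cdots\eta_n=c\prod_{j=1}^nq(\ell,\eta_j)
\]
for a constant $c>0$. Let $\kappa=[\omega_I]$, and suppose $q(\ell,\eta)=0$. Then $\int_F\eta\kappa^{n-1}=\int_F\eta^2\kappa^{n-2}=0$. The class $\eta|_F$ has type $(1,1)$, because $\Omega$ spans $H^{2,0}(M)$ and vanishes on $F$. By the Hodge--Riemann relations, $\eta|_F=0$. So, the image is spanned by the K\"ahler class $\kappa|_F$. It is also spanned by restrictions of integral classes.
\end{proof}

By Lemma~\ref{lm:rank}, we can identify $F$ with $(\R/\Z)^{2n}$, with coordinates $x_j,y_j$, so that the image is spanned by
\[
\mu=\sum_{j=1}^nd_j\,dx_j\wedge dy_j,\qquad d_j\in\Z_{>0}.
\]
Put $D=d_1\cdots d_n$. Let $p=(\xi_1,\eta_1,\ldots,\xi_n,\eta_n)$ be the dual coordinates on the fibers of $T^*F$. Define
\[
N_r=\{|p|<r\}\subset T^*F,\qquad\omega_\epsilon=\sum_{j=1}^n(d\xi_j\wedge dx_j+d\eta_j\wedge dy_j)+\epsilon\mu.
\]
The torus $F$ is Lagrangian for $\omega_J$. So, for some $R>0$, we may identify $(N_{3R},\omega_0)$ with a neighborhood of $F$ in $(M,\omega_J)$.

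\begin{lm}\label{lm:normal}
Every symplectic form $\omega$ sufficiently close to $\omega_J$ is isotopic to a symplectic form $\omega^\flat$ with $\omega^\flat|_{N_R}=\omega_\epsilon$ for some $\epsilon\in\R$. Moreover, $\omega^\flat\to\omega_J$ and $\epsilon\to0$ as $\omega\to\omega_J$.
\end{lm}

\begin{proof}
Define $\epsilon$ by $[\omega]|_F=\epsilon[\mu]$. On $N_{3R}$, the form $\omega-\omega_\epsilon$ is exact. Hodge theory on $F$ and the radial homotopy formula give a primitive $\nu$ that tends to zero on $\overline N_{2R}$ as $\omega\to\omega_J$. Fix a cutoff function $\chi$ supported in $N_{2R}$ and equal to $1$ on $N_R$. Set $\omega^\flat=\omega-d(\chi\nu)$. The segment from $\omega$ to $\omega^\flat$ consists of cohomologous symplectic forms, so Moser's theorem applies.
\end{proof}

\begin{lm}\label{lm:landau}
For $\epsilon\in\R$ and $0<s<R$, there is a Lagrangian torus $\Lambda_s$ in $(N_R,\omega_\epsilon)$ on which $|p|=s$, such that the following holds. The symplectic area of a disk in $N_R$ with boundary on $\Lambda_s$ is zero if $\epsilon=0$, and is an integer multiple of $\pi s^2/(nD\epsilon)$ if $\epsilon\neq0$.
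\end{lm}

\begin{proof}
If $\epsilon=0$, take $\Lambda_s=\{p=(s,0,\ldots,0)\}$. The form $\omega_0$ has a primitive vanishing on $\Lambda_s$, so all disks have area zero.

If $\epsilon\neq0$, put $b_j=\epsilon d_j$ and pass to the classical guiding center coordinates
\[
X_j=x_j+\eta_j/b_j\in\R/\Z,\qquad Y_j=y_j-\xi_j/b_j\in\R/\Z.
\]
The functions $X_j,Y_j,\xi_j,\eta_j$ identify $N_R$ with the product of a torus and a ball. Direct substitution gives
\[
\omega_\epsilon=\sum_{j=1}^n\Big(b_j\,dX_j\wedge dY_j-\frac1{b_j}\,d\xi_j\wedge d\eta_j\Big).
\]
Thus,
\[
\Lambda_s=\{Y_j=0,\ \ \xi_j^2+\eta_j^2=s^2/n,\ \ j=1,\ldots,n\}
\]
is an embedded Lagrangian torus. Consider a disk with boundary on $\Lambda_s$. Its $(X,Y)$ component lifts to $\R^{2n}$, with $Y$ constant along the boundary. So, this component contributes nothing to the area. The $(\xi_j,\eta_j)$ component contributes $-k_j\pi s^2/(n\epsilon d_j)$, where $k_j$ is the winding number of its boundary.
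\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:near}]
We make the choices in the following order. First, choose $\theta\in(0,\pi/4)$ for which Theorem~\ref{tm:conf} holds with our fiber $F$, and put $\Theta=\Theta_\theta$. Then \ref{it:sph} holds. By \eqref{eq:phase}, we have $\omega_J(v,\Theta v)=\cos\theta\,|v|^2_g$.

Second, apply Theorem~\ref{tm:conf}\ref{it:conf} with $V=N_R$ and $A=2E$ to obtain $W$. Choose $r\in(0,R)$ with $\overline N_r\subset W$.

Third, choose $\U$ so small that Lemma~\ref{lm:normal} applies to each $\omega\in\U$, and the resulting $\omega^\flat$ and $\epsilon$ satisfy
\begin{equation}\label{eq:small}
\omega^\flat(v,\Theta v)\geq\tfrac12|v|_g^2,\qquad nDE|\epsilon|<\pi(r/2)^2.
\end{equation}
The conclusion of Theorem~\ref{tm:tori} is invariant under symplectomorphisms. So, it suffices to prove it for $\omega^\flat$.

Let $s\in[r/2,r]$, and let $u$ be a non-constant $\Theta$-holomorphic disk with boundary on $\Lambda_s$ and $\int u^*\omega^\flat\leq E$. By the first inequality in \eqref{eq:small}, we have $\int u^*\omega^\flat>0$ and $\area_g(u)\leq2E$. The boundary of $u$ lies in $W$, so $u$ maps into $N_R$. There, $\omega^\flat=\omega_\epsilon$. If $\epsilon=0$, Lemma~\ref{lm:landau} gives $\int u^*\omega^\flat=0$. If $\epsilon\neq0$, Lemma~\ref{lm:landau} and the second inequality in \eqref{eq:small} give $\int u^*\omega^\flat>E$. In both cases we have a contradiction.

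Finally, let $\tau:M\to[0,1]$ be smooth, equal to $0$ on $N_{r/2}$, equal to $1$ outside $N_r$, and a function of $|p|$ in between. Each $t\in[0,1]$ is the value of $\tau$ on $\Lambda_s$ for some $s\in[r/2,r]$. Take $L_t$ to be such a torus.
\end{proof}

\section{Periods}\label{sec:per}

Let $\omega$ be a symplectic form of hyperk\"ahler type on a compact manifold $M$ with $b_2(M)\geq6$. Call a symplectic form {\bf fibered} if it equals $\omega_J$ for an irreducible hyperk\"ahler structure such that $(M,I)$ admits a Lagrangian fibration. The purpose of this section is to prove the following proposition.

\begin{pr}\label{pr:orbit}
There is a fibered form $\omega'$ such that every $C^\infty$ neighborhood of $\omega'$ contains a form $\psi^*\omega$ with $\psi$ a diffeomorphism of $M$.
\end{pr}

The proof rests on three theorems. Let $\Sy$ be the connected component containing $\omega$ in the space of symplectic forms of hyperk\"ahler type, with the $C^\infty$ topology.

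\begin{tm}[Amerik and Verbitsky \cite{AV}]\label{tm:av}
Any two cohomologous forms in $\Sy$ are related by a diffeomorphism of $M$.
\end{tm}

\begin{tm}[Entov and Verbitsky \cite{EV}]\label{tm:ev}
If $[\omega]$ is not proportional to a rational class, then each form in $\Sy$ with the same total volume as $\omega$ is a $C^\infty$ limit of pull-backs of $\omega$ by diffeomorphisms.
\end{tm}

Theorem~\ref{tm:ev} comes from Ratner's theorem, applied to the subgroup $\SO^0(2,b_2-3)$ of $\SO^0(3,b_2-3)$ and the monodromy lattice.

\begin{tm}[Hyperk\"ahler SYZ]\label{tm:syz}
Let $(M,I)$ be a compact K\"ahler irreducible holomorphic symplectic manifold. If there is a non-zero nef class $\ell\in H^{1,1}(M)\cap H^2(M,\Z)$ with $q(\ell)=0$, then $(M,I)$ admits a Lagrangian fibration.
\end{tm}

Theorem~\ref{tm:syz} is classical for K3 surfaces. For the other known deformation types, see \cite{BM,Mar,Mat,Yo,MR,MO}. In general, the line bundle with class $\ell$ is semiample by \cite{OAI}; see also \cite{EM}. The resulting fibration is Lagrangian by Matsushita's theorem \cite[Part III]{GHJ}.

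\begin{lm}\label{lm:fibered}
Every class $v\in H^2(M,\Q)$ with $q(v)>0$ is represented by a fibered form in $\Sy$.
\end{lm}

\begin{proof}
The rational quadratic space $v^\perp$ is indefinite of dimension at least five. By Meyer's theorem, it contains a primitive integral class $\ell$ with $q(\ell)=0$. Let $T=v^\perp\cap\ell^\perp\subset H^2(M,\R)$. The quotient $T/\R\ell$ has signature $(1,b_2-4)$, so $q$ is positive on a non-empty open subset of $T$.

An integral class in $v^\perp$ is orthogonal to all of $T$ only if it is a multiple of $\ell$. Hence, avoiding countably many hyperplanes and rescaling, we find $w\in T$ with $q(w)=q(v)$ and
\begin{equation}\label{eq:ns}
H^2(M,\Z)\cap v^\perp\cap w^\perp=\Z\ell.
\end{equation}

Write $\omega=\Re\Omega_0$, where $\Omega_0$ is the holomorphic symplectic form of a complex structure $I_0$ of K\"ahler type. The period map is surjective on each component of the moduli space of marked manifolds \cite[Theorem 8.1]{Hu}. So, there is a path $I_t$ of irreducible holomorphic symplectic structures of K\"ahler type on $M$ such that $H^{2,0}(M,I_1)$ is spanned by $v+\sqrt{-1}w$. Choose a path of holomorphic symplectic forms $\Omega_t$ with $[\Omega_1]=v+\sqrt{-1}w$. By Yau's theorem, each $\Omega_t$ equals $\omega_J+\sqrt{-1}\omega_K$ for a hyperk\"ahler structure with $I=I_t$. Thus, $\Re\Omega_1$ belongs to $\Sy$ and represents $v$.

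It remains to find a Lagrangian fibration of $(M,I_1)$. By \eqref{eq:ns}, its N\'eron--Severi group is $\Z\ell$. So, every curve pairs with $H^2(M,\R)$ as a multiple of $q(\ell,\cdot)$. Since $q(\ell)=0$, this functional has constant sign on the positive cone of $H^{1,1}(M,\R)$. A curve pairs positively with a K\"ahler class, and therefore with the whole positive cone. By \cite{Bo}, a class in the positive cone is K\"ahler if it is positive on all rational curves. Hence the K\"ahler cone equals the positive cone. One of $\pm\ell$ lies in its closure and is nef. Now apply Theorem~\ref{tm:syz}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:orbit}]
Multiplication by a positive constant preserves $\Sy$ and the set of fibered forms. If $[\omega]$ is proportional to a rational class, Lemma~\ref{lm:fibered} gives a fibered form $\omega'\in\Sy$ cohomologous to $\omega$. By Theorem~\ref{tm:av}, the form $\omega'$ is itself a pull-back of $\omega$. Otherwise, take any fibered form in $\Sy$, rescale it to have the volume of $\omega$, and apply Theorem~\ref{tm:ev}.
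\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{tm:tori}]
Let $\omega'$ be the fibered form of Proposition~\ref{pr:orbit}. Apply Theorem~\ref{tm:near} to $\omega'$ and $E$ to obtain a neighborhood $\U$. There is a diffeomorphism $\psi$ with $\psi^*\omega\in\U$. So, the required $\Theta,\tau,L_t$ exist for $\psi^*\omega$. Transporting them by $\psi$ proves the theorem for $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:main}]
Apply Theorem~\ref{tm:tori} with $E=3C$. Let $f\in C^\infty([0,1])$ satisfy $\osc f\leq C$, and put $H=f\circ\tau$. Then $\osc H<E/2$, and $H$ takes the constant value $f(t)$ on $L_t$. Theorem~\ref{tm:control}, applied to $H$ and to $-H$ with $L=L_t$, gives
\[
c(H)\geq f(t),\qquad c(-H)\geq-f(t),\qquad t\in[0,1].
\]
Since $H$ is autonomous, $\overline H=-H$. Therefore,
\[
\osc f\leq c(H)+c(-H)=\gamma(\phi_H)\leq\|\phi_H\|\leq\osc H=\osc f.\qedhere
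\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cy:metric}]
Let $X=\{z_1,\ldots,z_k\}$ be a metric space with metric $d$ and diameter at most $C$, where $C>0$. Choose functions $b_1,\ldots,b_k\in C^\infty([0,1])$ with disjoint supports, each with maximum $1/2$ and minimum $-1/2$. For $z\in X$, put
\[
f_z=\sum_{j=1}^kd(z,z_j)\,b_j.
\]
Then
\[
\osc(f_z-f_{z'})=\max_j|d(z,z_j)-d(z',z_j)|=d(z,z')\leq C.
\]
Let $\tau$ be as in Theorem~\ref{tm:main}. Functions of $\tau$ Poisson commute, so $f\mapsto\phi_{f\circ\tau}$ is a homomorphism. Hence $z\mapsto\phi_{f_z\circ\tau}$ is isometric for both metrics.
\end{proof}

\end{document}
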